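# Super-roughness of stepped surfaces with independent Gamma weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** A large random 3-dimensional Young diagram looks locally like a random lozenge tiling of the plane, whose height has variance of order $\log n$ in a box of size $n$. Independent random weights are predicted to change this to $(\log n)^2$, however weak the randomness. We prove the lower bound of order $(\log n)^2$ for Gamma weights, at every disorder strength and every slope in the interior of the slope triangle. The constant is a fixed fraction of an explicit amplitude that agrees with the two-loop renormalization group. The proof rests on the fact that a point force on the surface acts on the weights by a measure-preserving transformation.

## 1 Introduction

### 1.1 Stepped surfaces in a random medium

**1.1.1.** Okounkov and Reshetikhin [OR] computed the local geometry of a large random 3-dimensional Young diagram and asked how universal the answer is. It is now known not to depend on the boundary conditions [A], as conjectured in [CKP]. The local limit has Gaussian free field fluctuations with logarithmic variance [KOS]. These survive weak interactions [GMT] and the passage to low temperature Ising interfaces [LL].

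**1.1.2.** Impurities are expected to destroy this universality. Following Cardy and Ostlund [CO], Toner and DiVincenzo [TD] predicted that a crystal surface in a random medium is *super-rough*, with height variance of order $(\log n)^2$. Zeng, Leath and Hwa [ZLH] predicted that dimers with independent random weights are in this phase at all temperatures. See [P] for numerics and renormalization group computations.

Duits and Van Peski [DV] showed that Gamma weights on the Aztec diamond are solvable, and obtained results on the free energy and the turning points. Weights that are constant along rows [BPZ, MT] belong to a different universality class. We know of no published proof that independent weights make the bulk variance grow faster than $\log n$.

### 1.2 Asymptotics

**1.2.1.** Give the lozenges of one of the three types independent $\mathrm{Gamma}(\alpha)$ weights, and give the others weight 1. Equivalently, take a positive density of nonintersecting strict-weak polymers [CSS, OO]. Large $\alpha$ means weak disorder.

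Let $\sigma$ be the quenched surface tension. Theorem 2 computes it and shows that $\kappa^2=\det\nabla^2\sigma(p)>\pi^2$ at every interior slope $p$. Let $h$ be the height function in a plane state of slope $p$ (Definition 1), and let $\mathcal W_n^2$ be the expected empirical variance of $h(y)-p\cdot y$ over an $n\times n$ box. Our main result, Theorem 3, is that for all $\alpha>0$ and all interior $p$,
$$
\liminf_{n\to\infty}\frac{\mathcal W_n^2}{(\log n)^2}\ \ge\ \frac{\eta}{16\pi^2}\Big(1-\frac{\pi^2}{\kappa^2}\Big)^2>0,\qquad \eta=\frac1{2500}.
$$

**1.2.2.** Pull the surface at a point $y$ with a force $\mu$, and let $Y(y)$ be the resulting free energy. Subtracting the mixed second difference of $Y$ from the logarithms of the weights preserves their law. This bounds a second moment of the height from below by a *first* moment in the pulled surface (Theorem 1).

When $\mu$ is large, that first moment is given by a variational problem. Its second order term in $\mu$ contains a resonance, which supplies the extra logarithm.

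### 1.3 Universality

Theorem 3 also shows that smooth averages of $h$ at scale $r$ have variance at least $c\log r$. Thus arbitrarily weak Gamma disorder takes the surface out of the universality class of [OR]. We do not prove a matching upper bound. The constant is discussed in Section 4.4.

## 2 Surfaces with Gamma weights

### 2.1 Configurations

**2.1.1.** Write $y=(x,t)\in\mathbb Z^2$, and let $D_1,D_2$ be the forward differences. A *height function* is a map $h:\mathbb Z^2\to\mathbb Z$ for which
$$
\mathsf n(y)=h(y+e_1)-h(y),\quad \mathsf s(y)=h(y+e_1+e_2)-h(y),\quad \mathsf j(y)=h(y)-h(y+e_2)
$$
take values in $\{0,1\}$. Up to constants, height functions are lozenge tilings. Their level lines are nonintersecting paths. The three variables record that a path is at $x$ at time $t$, stays at $x$, or jumps from $x-1$ to $x$. Thus
$$
\mathsf n(x,t)=\mathsf s(x,t)+\mathsf j(x+1,t),\qquad \mathsf n(x,t+1)=\mathsf s(x,t)+\mathsf j(x,t).\tag{1}
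$$

**2.1.2.** Interpolate $h$ linearly on triangles. Its gradient lies in $\Delta=\{0\le -p_2\le p_1\le1\}$. A Lipschitz function with gradient in $\Delta$ is called *admissible*, and its integer part is a height function. The density of $\mathsf s$ at slope $p$ is $\rho=p_1+p_2$. A slope is *$\delta$-interior* if its distance to $\partial\Delta$ is at least $\delta$.

A partially defined integer function extends to a height function if and only if $h(y')-h(y)\le\max_{q\in\Delta}q\cdot(y'-y)$ for all pairs of points [CKP]. In particular, two pieces lying within $d$ of a function with $\delta$-interior gradient can be joined across a gap of width $Cd/\delta$.

### 2.2 Probabilities

**2.2.1.** Let the $a(y)=e^{\xi(y)}$ be independent with density $a^{\alpha-1}e^{-a}/\Gamma(\alpha)$, and put $\mathrm{wt}(h)=\prod a(y)^{\mathsf s(y)}$. Given boundary values on a square, $h$ is sampled proportionally to $\mathrm{wt}(h)$. A *force* $\mu$ at $y$ is an extra factor $e^{\mu h(y)}$. These measures are stochastically increasing in the boundary values [Sh].

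Let $\xi_\beta$ be the quantile coupling of the variables $\xi$ with different shapes $\beta$, and put $w=\partial_\beta\xi_\beta|_{\beta=\alpha}$. Locally uniformly in $\beta$, the first two derivatives of $\xi_\beta$ are $O(1+\xi_\beta^2)$, so they have all moments. Differentiating $\mathsf E F(\xi_\beta)$ gives
$$
\mathsf E\,(\xi-\psi(\alpha))F(\xi)=\mathsf E\,wF'(\xi),\qquad \psi=\Gamma'/\Gamma.\tag{2}
$$

**2.2.2.** The cylinder of circumference $L$ with $N$ paths, $0<N<L$, is defined by $h(y+Le_1)=h(y)+N$. For fields $B$ and $B'=B+\mu$, consider on $t_-\le t\le t_+$ the weight
$$
\mathrm{wt}(h)\exp\big(Bh(0,t_-)+\mu h(y)-B'h(0,t_+)\big).
$$
The transfer matrices are nonnegative and have a fixed primitive pattern of nonzero entries. By Birkhoff's contraction theorem, these measures converge as $t_\pm\to\pm\infty$, uniformly in the end conditions. This holds almost surely, and also for any weights periodic in $t$.

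Denote the limit by $\langle\cdot\rangle_y$, and by $\langle\cdot\rangle^B$ when $\mu=0$. Define $Y$ up to a constant by
$$
Y(y')-Y(y)=\log\big\langle e^{\mu(h(y')-h(y))}\big\rangle_y .
$$

**Definition 1.** Fix $p$ in the interior of $\Delta$ and put $b_p=-\partial_2\sigma(p)$, with $\sigma$ as in Section 3. Take $N=\lfloor p_1L\rfloor$ and $B$ uniform in $[b_pL,\,b_pL+\sqrt L]$, and sample $h$ from $\langle\cdot\rangle^B$. A *plane state of slope $p$* is any limit point, as $L\to\infty$, of the joint law of $a$ and the increments of $h$.

A plane state is translation invariant. Its weights are independent Gamma variables, and given the weights it is a Gibbs measure. Lemma 8 shows that it does have slope $p$.

### 2.3 An exact identity

**2.3.1.** For now let the weights have period $M$ in $t$. Define
$$
\mathcal T_{B,B'}\,\xi=\xi-D_1D_2Y .
$$
This is a binary Darboux transformation [MS].

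**Lemma 1.** For $B<B'<B''$ we have $\mathcal T_{B',B''}\mathcal T_{B,B'}=\mathcal T_{B,B''}$.

*Proof.* Put $\epsilon=(-1)^{N-1}$ and consider the equations
$$
\begin{aligned}
f(x,t+1)&=a(x,t)f(x,t)+f(x-1,t),& f(x-L,t)&=\epsilon e^{B}f(x,t),\\
g(x,t)&=a(x,t)g(x,t+1)+g(x+1,t+1),& g(x+L,t)&=\epsilon e^{B'}g(x,t).
\end{aligned}\tag{3}
$$
The transfer matrices are the $N$th exterior powers of these evolutions. Their Perron vectors over a period are limits of decomposable vectors, hence decomposable. So they are the maximal minors of a column $f$ and a row $g$ of $N$ solutions.

The $N\times N$ matrix $\Omega(x,t)=(e^\mu-1)^{-1}\sum_{i=x}^{x+L-1}f(i,t)g(i,t)$ satisfies
$$
\Omega(x+1,t)-\Omega(x,t)=f(x,t)g(x,t),\qquad \Omega(x,t)-\Omega(x,t+1)=f(x-1,t)g(x,t+1).\tag{4}
$$
By the Cauchy–Binet formula, $\det\Omega\neq0$ and $D_1\log\det\Omega=\log\langle e^{\mu\mathsf n(y)}\rangle_y=D_1Y$.

Let $\Omega_0,\dots,\Omega_3$ be the values of $\Omega$ at $(x,t)$, $(x+1,t)$, $(x,t+1)$, $(x+1,t+1)$, and let $d_i=\det\Omega_i$. The transformed weight is $a'=a\,d_1d_2/(d_0d_3)$.

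We claim that $f'(x,t)=\Omega(x+1,t)^{-1}f(x,t)$ solves the first equation of (3) for $a'$. Put
$$
z_3=\Omega_2^{-1}f(x,t+1),\quad z_0=\Omega_2^{-1}f(x-1,t),\quad c_i=1+g(x,t+1)z_i=d_i/d_2 .
$$
The formula for the inverse of a rank one perturbation gives
$$
f'(x,t+1)-f'(x-1,t)=\frac{z_3}{c_3}-\frac{z_0}{c_0},\qquad
af'(x,t)=\frac{d_0}{d_1}\,\Omega_0^{-1}\Omega_2(z_3-z_0)=\frac{d_0c_3}{d_1}\Big(\frac{z_3}{c_3}-\frac{z_0}{c_0}\Big),
$$
which proves the claim.

Let $\tilde g,\tilde\Omega$ be defined with $B''$ in place of $B'$. Put $\Omega'=\Omega^{-1}\tilde\Omega$ and $g'=\tilde g-g\Omega'$. Direct substitution shows that $(\Omega',f',g')$ satisfies (4). Comparing the two routes around a unit square, and using $f'\ne0$, shows that $g'$ solves the second equation of (3) for $a'$. The fields of $f'$ and $g'$ are $B'$ and $B''$.

The minors of $f'$ and $g'$ are eigenvectors of the transfer matrices of $a'$ over a period. They are nonzero because $\Omega'$ is invertible. As $B'\downarrow B$ they tend projectively to the positive minors of $f$ and $\tilde g$. For a continuous family of eigenvectors of primitive matrices, being the Perron vector is an open and closed condition. So they are the Perron vectors for all $B'\in(B,B'')$. The lemma now follows from $\det\Omega'=\det\tilde\Omega/\det\Omega$. ∎

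**2.3.2.** The next statement is in the spirit of the Burke property of a single polymer [Se].

**Lemma 2.** $\mathcal T_{B,B'}$ preserves the law of independent Gamma weights on the $L\times M$ torus.

*Proof.* By Lemma 1, $\beta\mapsto\mathcal T_{B,\beta}$ is the flow of the bounded smooth vector field
$$
\dot\xi=-D_2\langle\mathsf n\rangle^\beta .\tag{5}
$$
This flow clearly conserves $\sum\xi$.

Take $f,g$ with the same field $\beta$. Then $\Pi=\sum_{i=0}^{L-1}f(i,t)g(i,t)$ does not depend on $t$, and $\langle\mathsf n\rangle^\beta=g\Pi^{-1}f$. The function $I(x,t)=g(x,t)\Pi^{-1}f(x-1,t)$ is doubly periodic, and (3) gives
$$
a\,D_2\langle\mathsf n\rangle^\beta=I(x,t)-I(x+1,t+1).
$$
So $\sum a$ is conserved, and hence so is the density $\exp\sum(\alpha\xi-e^\xi)$.

It remains to compute the divergence. Let $\mathcal C(F,F')$ be the sum of the covariances of $F$ with all translates of $F'$ by multiples of $Me_2$. This is a symmetric bilinear form, and the divergence of (5) is $-\sum_y\mathcal C(\mathsf s(y),D_2\mathsf n(y))$. By (1),
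$$
2\,\mathcal C(\mathsf s,D_2\mathsf n)=D_2\big[\mathcal C(\mathsf n,\mathsf n)\big]+D_1\big[\mathcal C(\mathsf j,\mathsf j)\big],
$$
which sums to zero over the torus. ∎

**2.3.3.** Let $\phi$ be a finitely supported function on $\mathbb Z^2$. Put
$$
X=\sum\phi\,D_1D_2h,\qquad W=\sum\phi\,D_1D_2Y,\qquad \Xi=\sum\phi\,(\xi-\psi(\alpha)).
$$
Then $\Xi\circ\mathcal T_{B,B'}=\Xi-W$, so Lemma 2 gives $\mathsf EW^2=2\,\mathsf E\,\Xi W$. By (5), $W=\int_B^{B'}\langle X\rangle^\beta\circ\mathcal T_{B,\beta}\,d\beta$. Cauchy–Schwarz and Lemma 2 then give $\mathsf EW^2\le\mu\int_B^{B'}\mathsf E(\langle X\rangle^\beta)^2d\beta$.

Since $X$ and $W$ are bounded, both relations pass to the limit $M\to\infty$. On the infinite cylinder we apply (2), using
$$
\frac{\partial\,(Y(y')-Y(y))}{\partial\xi(z)}=\langle\mathsf s(z)\rangle_{y'}-\langle\mathsf s(z)\rangle_y .
$$
Translation invariance now yields the following.

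**Theorem 1.** On the infinite cylinder with independent Gamma weights,
$$
\frac1\mu\int_B^{B+\mu}\mathsf E\big(\langle X\rangle^\beta\big)^2d\beta\ \ge\ \frac{\mathsf EW^2}{\mu^2}\ =\ \frac2{\mu^2}\sum_z\Theta_\phi(z)\ \mathsf E\big[w(z)\langle\mathsf s(z)\rangle_0\big],
$$
where $\Theta_\phi$ is the result of applying $D_1D_2$ to $z\mapsto\sum_y\phi(y)\phi(y+z)$.

## 3 Surface tension

### 3.1 Partition functions of squares

**3.1.1.** In this subsection the shape is any $\beta\in[\alpha/2,2\alpha]$. Let $Z(b)$ be the partition function of an $\ell\times\ell$ box with boundary values $b$, and let $F_\ell(b)=\mathsf E\log Z(b)$. Boundary values are always restrictions of height functions. Call a function *flat of slope $q$* if it is within a fixed constant of an affine function with gradient $q$. We use four facts.

*Concentration.* The function $\log Z(b)$ is 1-Lipschitz in each $\xi(y)$, and there are at most $2^{4\ell}$ choices of $b$ up to constants. By Bernstein's inequality for martingales, $\max_b|\log Z(b)-F_\ell(b)|$ is $O(\ell^{7/4})$ in mean, and also with probability $1-O(e^{-c\ell^{3/2}})$.

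*Grids.* In a large square, fix $h$ on a grid of mesh $\ell$ and sum over the rest. Then average over the $\ell^2$ positions of the grid by Hölder's inequality. This gives
$$
\sum_h\mathrm{wt}(h)\exp\Big(-\ell^{-2}\sum_{\text{all }\ell\text{-boxes}}F_\ell(h|_{\partial\,\mathrm{box}})\Big)\le e^{\mathrm{Err}},\tag{6}
$$
where $h$ runs over all height functions up to constants. The term $\mathrm{Err}$ comes from concentration, from the number of grid configurations, and from a boundary layer of width $\ell$. It is $O(\ell^{-1/4}\cdot\text{area}+\ell\cdot\text{perimeter})$.

*Padding.* By Section 2.1.2, boxes with flat boundary values of a $\delta$-interior slope can be placed inside a larger such box, with gaps of width $C/\delta$. This loses $O(\ell/\delta)$ of $F$ per box.

*Balancing.* We have $Z(b)Z(b')\le Z(\lfloor\frac{b+b'}2\rfloor)\,Z(\lceil\frac{b+b'}2\rceil)$, by a swapping argument as in [Sh]. Indeed, $h+h'$ determines $\mathrm{wt}(h)\mathrm{wt}(h')$ and the unoriented level lines of $h-h'$. The number of pairs with a given sum and given boundary values is $0$ or $2^{\#\text{loops}}$. For the balanced boundary values it is not $0$.

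Iterating, any $b_1,\dots,b_n$ can be replaced by boundary values within 1 of their average without decreasing $\sum F_\ell(b_i)$.

**3.1.2.** Let $\sigma_0$ be the surface tension of uniform tilings [CKP]. It vanishes on $\partial\Delta$, and
$$
\nabla\sigma_0=\Big(\log\frac{\sin\pi\rho}{\sin\pi(1-p_1)},\ \log\frac{\sin\pi\rho}{\sin(-\pi p_2)}\Big).\tag{7}
$$

**Lemma 3.** There is a convex $\frac13$-Hölder function $\sigma=\sigma(\cdot,\beta)$ on $\Delta$ with the following properties.

(a) $\sigma_0-\rho\log\beta\le\sigma\le-\rho\,\psi(\beta)$.

(b) If the average of $b_1,\dots,b_n$ is flat of slope $q$, then $\frac1n\sum F_\ell(b_i)\le-\ell^2\sigma(q)+C\ell^{11/6}$.

(c) If $b$ is flat of an $\ell^{-1/2}$-interior slope $q$, then $F_\ell(b)\ge-\ell^2\sigma(q)-C\ell^{11/6}$.

*Proof.* By padding, $\sigma(q)=-\lim\ell^{-2}F_\ell(\lfloor q\cdot y\rfloor)$ exists for $\delta$-interior $q$, and $F_\ell(b)\le-\ell^2\sigma(q)+C\ell/\delta$ for flat $b$. Balancing gives convexity.

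A single tiling gives the upper bound in (a). For $0<\gamma\le1$, the inequality $Z^\gamma\le\sum\mathrm{wt}^\gamma$ gives
$$
\gamma\sigma\ge\sigma_0-\rho\log\big(\Gamma(\beta+\gamma)/\Gamma(\beta)\big).
$$
The case $\gamma=1$ completes (a). Optimizing in $\gamma$ gives $|\sigma+\rho\psi(\beta)|\le C|\sigma_0|^{1/2}\le C\,\mathrm{dist}(\cdot,\partial\Delta)^{1/3}$. With convexity, this is the Hölder bound.

For (b), add a fraction $\ell^{-1/2}$ of flat boundary values whose slope is the center of $\Delta$. Then balance, and use the bound for flat $b$ and the Hölder bound.

For (c), apply (6) to a huge box with flat boundary values of slope $q$. The average of $h$ over the positions of the $\ell$-box is flat of slope $q$. So balancing produces a flat $b$ with $F_\ell(b)\ge-\ell^2\sigma(q)-C\ell^{7/4}$. Padding transfers this to every flat $b$ on a box larger by $C\ell^{1/2}$. ∎

**3.1.3.** Let $Q_s=[-s,s]^2$ and $\ell=\lceil s^{1/4}\rceil$. Let $\bar h$ be the average of the translates of $h$ over an $\ell^2\times\ell^2$ block. It is flat on every $\ell$-box.

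**Lemma 4.** With probability $1-O(s^{-20})$, the following hold for $Q=Q_s$ and for its concentric subsquares of comparable size. First,
$$
\sum_h\mathrm{wt}(h)\exp\int_Q\sigma(\nabla\bar h)\le\exp(Cs^{2-1/24}).\tag{8}
$$
Second, suppose $g$ has $\delta$-interior gradient with $\delta\ge s^{-1/10}$, and $|b-g|\le d$ on $\partial Q$ with $\sqrt s\le d\le c\delta s$. Then the $h$ with boundary values $b$ and $|h(0)-g(0)|\le C\sqrt s$ have total weight at least
$$
\exp\Big(-\int_Q\sigma(\nabla g)-Csd/\delta-Cs^{2-1/24}\Big).\tag{9}
$$

*Proof.* Take the event that every $\ell$-box satisfies the concentration bound and has $\sum|\xi|\le C\ell^2$. Then (8) follows from (6) and Lemma 3(b).

For (9), fix $h=\lfloor\bar g\rfloor$ on a grid of mesh $\ell$, and join it to $b$ across a collar of width $Cd/\delta$. Apply Lemma 3(c) and Jensen's inequality. ∎

### 3.2 The formula

**3.2.1.** For $\theta\in\mathbb R$ and $\lambda>0$, put $\kappa^2=\pi^2+1/\lambda$ and $y(s)=s+\pi\lambda\coth\pi s$. Define
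$$
U=\frac12+\frac1\pi\int_0^\infty\frac{\theta\,ds}{\theta^2+y(s)^2},\qquad
V=\int_0^\infty\Big(\frac1{1+s}-\frac{y(s)\coth\pi s}{\theta^2+y(s)^2}\Big)ds .
$$
Let $U_1,V_1$ be their values at $(\theta+\alpha,\lambda)$, and let $U_2,V_2$ be their values at $(\theta,\lambda)$. Let $H(\alpha)=\alpha+\log\Gamma(\alpha)-\alpha\psi(\alpha)$, the differential entropy of $\xi$. The next lemma is proved in the Appendix.

**Lemma 5.**

(a) $V_\theta=-U_\lambda$, $V_\lambda=\kappa^2U_\theta$, and $U_\theta>0$.

(b) The map $p=(U_1,-U_2)$ is a diffeomorphism of the half-plane onto the interior of $\Delta$, and $J=U_{1\theta}U_{2\lambda}-U_{1\lambda}U_{2\theta}>0$.

(c) There is a bounded function $\sigma^*$, smooth in $(p,\alpha)$, with $\nabla\sigma^*=-(V_2,V_1)$. Its Hessian is the quadratic form $J(d\theta^2+\kappa^2d\lambda^2)$, and $\det\nabla^2\sigma^*=\kappa^2$.

(d) For $\lambda\ge1$, $\sigma^*=\sigma_0-\rho\log\alpha+O(\rho/\lambda)$. The function $\sigma^*$ is integrable in $\theta$, and $\int\sigma^*d\theta\to-\alpha\psi(\alpha)$ as $\lambda\to0$.

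(e) $\int_\Delta(1-\log\lambda)\,dp=H(\alpha)$ for almost every $\alpha$.

This is an instance of Donaldson's construction [D] of critical points of functionals of the Hessian determinant. Here the functional is $\int\log(\det\nabla^2\sigma-\pi^2)$.

**3.2.2.** We use the following results on the honeycomb lattice with positive $L\times L$ periodic weights.

- The spectral curve is a Harnack curve with $\mathsf g=\binom{L-1}2$ compact ovals. The surface tension per site $\sigma_L$ has Monge–Ampère measure $\pi^2dp+L^{-2}\sum A_i\delta_{p_i}$. Here the $p_i$ are the interior points of $\Delta\cap L^{-1}\mathbb Z^2$ and the $A_i$ are the areas of the holes of the amoeba [KOS, KO].
- Fix the zig-zag monodromies. Then weights modulo gauge correspond bijectively to the areas $A_i\ge0$ together with one point $(z_i,w_i)$ on each oval [KO].
- This correspondence takes the Poisson bracket of [GK] to $\{\log z_i,\log w_j\}=\delta_{ij}$ [GI, Theorem 1.1]. By continuity this holds wherever the ovals are nondegenerate.

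The forms $\omega_j=(\partial\log w/\partial A_j)\,d\log z$ are, up to orientation, the holomorphic differentials normalized on the ovals. The Liouville volume is $\det\big(\omega_j(z_i,w_i)\big)\,dA$. This determinant does not vanish on the product of the ovals [KO], and its integral there is 1. Hence the Liouville volume projects to Lebesgue measure in the variables $A_i$.

**Lemma 6.** Let $m=\det\nabla^2\sigma-\pi^2$, where $\sigma=\sigma(\cdot,\alpha)$ and the Hessian is taken almost everywhere. Then $\log m$ is integrable and $\int_\Delta(1+\log m)\,dp\ge H(\alpha)$.

*Proof.* Repeat an $L\times L$ sample of $\xi$ periodically. By Lemma 4, $\sigma_L\to\sigma$ locally uniformly, in probability. By the law of large numbers, there is a set $\mathcal G\subset\mathbb R^{L^2}$ of volume at least $e^{L^2(H(\alpha)-o(1))}$ on which $\sigma_L$ is close to $\sigma$ and $\sum\xi^2\le CL^2$. We bound this volume from above.

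The $3L-2$ Fourier modes of $\xi$ with $k_1$, $k_2$ or $k_1+k_2$ equal to zero contribute a factor $e^{O(L\log L)}$. When they are fixed, the other $2\mathsf g$ modes parametrize a symplectic leaf. The logarithms of the face weights are $\pm(\xi(y)-\xi(y-e_1-e_2))$. Their Poisson bracket is a convolution whose symbol has modulus
$$
|1-e^{ik_1}|\,|1-e^{ik_2}|\,|1-e^{i(k_1+k_2)}| .
$$
Each of these three factors has product $L^{L-2}$ over the $2\mathsf g$ modes. So Lebesgue and Liouville volumes agree up to a factor $e^{O(L\log L)}$.

It remains to bound the volume of the possible vectors $A$. By weak continuity of Monge–Ampère measures, $L^{-2}\sum A_i\delta_{p_i}$ is close on $\mathcal G$ to a fixed measure $\mathfrak m\ge0$, whose absolutely continuous part is $m\,dp$. Also, $n$ nonnegative numbers with sum at most $S$ fill a volume at most $(eS/n)^n$.

Since $\sigma_L$ is bounded, the holes whose slopes are at distance between $d$ and $2d$ from $\partial\Delta$ have total area $O(L^2/d^2)$. They contribute at most $\exp(CL^2d\log\frac1d)$, and these exponents are summable over dyadic $d$. The same bound shows that $\log^+m$ is integrable.

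Divide the rest of $\Delta$ into cells $E$. A cell contributes $\exp\big(L^2|E|(1+\log\frac{\mathfrak m(E)}{|E|})+o(L^2)\big)$. Refining the cells proves the lemma. ∎

**Theorem 2.** For every $\alpha>0$, $\sigma(\cdot,\alpha)=\sigma^*$. In particular, $\sigma$ is smooth in $(p,\alpha)$ in the interior of $\Delta$, and $\det\nabla^2\sigma=\pi^2+1/\lambda$.

*Proof.* Both sides are continuous in $\alpha$, so we may assume that Lemma 5(e) holds. The function $\log(\det A-\pi^2)$ is strictly concave on positive matrices with $\det A>\pi^2$. Therefore
$$
\mathcal D=\lambda\,\mathrm{cof}(\nabla^2\sigma^*):\nabla^2(\sigma-\sigma^*)-\log(\lambda m)\,dp
$$
is a nonnegative measure. It vanishes only if $\sigma-\sigma^*$ is affine.

By Lemma 5(a) and (c), the first term of $\mathcal D$ equals $\lambda(\partial_\lambda^2+\kappa^2\partial_\theta^2)(\sigma-\sigma^*)\,d\theta\,d\lambda$. Put $S(\lambda)=\int(\sigma-\sigma^*)\,d\theta$. Since $\int\rho\,d\theta=\alpha$, Lemmas 3(a) and 5(d) give
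$$
\limsup_{\lambda\to0}S\le0\le\liminf_{\lambda\to\infty}S.\tag{10}
$$
They also give $S=O(\log\lambda)$ at infinity.

Integrate $\mathcal D$ against $(1-\varepsilon/\lambda)_+(1-\lambda/\Lambda)_+$. A cutoff in $\theta$ removes the term $\partial_\theta^2$, because $\sigma$ and $\sigma^*$ are bounded. Integrate by parts in $\lambda$ and let $\varepsilon\to0$. The first term of $\mathcal D$ contributes at most
$$
S(\Lambda)-\frac2\Lambda\int_0^\Lambda S=\Lambda^2\frac d{d\Lambda}\Big(\Lambda^{-2}\int_0^\Lambda S\Big).
$$
If this were at least $c>0$ for all large $\Lambda$, integrating from $\Lambda$ to $\infty$ would give $\Lambda^{-1}\int_0^\Lambda S\le-c$, contrary to (10). So its lower limit is at most 0.

By Lemmas 6 and 5(e), $\int\log(\lambda m)\,dp\ge0$. Hence $\mathcal D=0$. The affine function $\sigma-\sigma^*$ vanishes on the side $\rho=0$, so it equals $c\rho$. Finally (10) gives $c=0$. ∎

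## 4 Asymptotics

Fix $\alpha$, an interior slope $p$, and a small closed disc $\mathcal N$ around $p$. Put $\nu=1/25$ and $\sigma_\alpha=\partial_\alpha\sigma$. We say that a function is *$e$-close to slope $q$* on a set if it is within $e$ of an affine function with gradient $q$ there. Minimizers are taken among admissible functions with given boundary values.

### 4.1 Flatness

**4.1.1.** Let $\mathcal J(g)=\int_{Q_s}\sigma(\nabla g)-\mu g(0)$, with $0\le\mu\le s$.

**Lemma 7.** Each of the following holds with probability $1-O(s^{-20})$ over the weights in $Q_s$, simultaneously for all boundary values $b$.

(a) There is a minimizer $u$ of $\mathcal J$ with $|u-b|\le s^{1-\nu}$ on $\partial Q_s$ and the following property. With probability $1-e^{-s}$, the surface $h$ with force $\mu$ at $0$ is within $s^{1-\nu}$ of an admissible $g$ such that $g=u$ on $\partial Q_s$ and $\mathcal J(g)\le\mathcal J(u)+s^{2-\nu}$.

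(b) Let $\mu=0$ and $s^{-\nu}\le\varepsilon\le c$. If $b$ is $\varepsilon s$-close to a slope $q\in\mathcal N$, then
$$
\Big\langle\sum_{Q_s}w\,\mathsf s\Big\rangle=-|Q_s|\big(\sigma_\alpha(q)+O(\sqrt\varepsilon)\big).
$$

*Proof.* (a) Extend $b$ to an admissible function $g_0$ on the plane, and normalize $g_0(0)=0$. Let $\delta=s^{-1/24}$, let $p_0$ be the center of $\Delta$, and put $h_0=\lfloor(1-\delta)g_0+\delta p_0\cdot y\rfloor$. Sample $h'$ with force $\mu$, subject to $h'=h_0$ outside $Q_{s-3\ell^2}$. By monotonicity we can couple so that $|h-h'|\le C\delta s$.

Take $g=\bar h'$, and let $u$ be a minimizer with boundary values $\bar h_0$. The function $(1-\delta)u+\delta\bar h_0$ has $c\delta^2$-interior gradient, and its value of $\mathcal J$ is at most $\mathcal J(u)+C\delta s^2$. Use it in (9) and compare with (8).

(b) Let $\gamma=\sqrt\varepsilon$. For $\beta=\alpha$ and $\beta=\alpha\pm\gamma$, Lemma 4 and Jensen's inequality give $\log Z(b)=-|Q_s|(\sigma(q,\beta)+O(\varepsilon))$. Replacing $\xi_{\alpha\pm\gamma}$ by $\xi\pm\gamma w$ changes $\log Z$ by $O(\gamma^2s^2)$. Since $\log Z$ is convex in $\xi$, its derivative in the direction $w$ lies between the two difference quotients. ∎

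**4.1.2.** We record four deterministic estimates. A function with bounded gradient, on a square or a thick annulus of size $s$, satisfies
$$
\operatorname{osc} v\le C+C\sqrt{\log s}\,\|\nabla v\|_2 .\tag{11}
$$
If $u$ minimizes $\mathcal J$ and $g=u$ on the boundary, comparison with $(u+g)/2$ gives
$$
c\int_{\{\nabla u\in\mathcal N\}}|\nabla g-\nabla u|^2\le\mathcal J(g)-\mathcal J(u).\tag{12}
$$

A minimizer without force is a viscosity solution of $\chi(\nabla u)\,\nabla^2\sigma(\nabla u):\nabla^2u=0$, where $\chi$ is a cutoff supported inside $\Delta$. Savin's theorem [Sa] says that a viscosity solution with small supremum norm is $C^{2,\gamma}$ in the interior, provided the equation is smooth and uniformly elliptic near the zero solution. Combine it with the Schauder estimates. If $u$ is $\varepsilon s$-close on $Q_s$ to a slope $q$ near $p$, with $\varepsilon\le\varepsilon_0$, then
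$$
|\nabla u-q|+s|\nabla^2u|\le C\varepsilon\quad\text{on }Q_{s/2}.\tag{13}
$$

Now let $g$ be $e$-close on $Q_s$ to a slope $q$ near $p$, with $e\le\varepsilon_0s$. Suppose $\int\sigma(\nabla g)$ exceeds its minimum by at most $\mathcal E$. By truncation, the minimizer is also $e$-close to slope $q$. Apply (13) to it, and then (12) and (11). We find that on $Q_{s/K}$ the function $g$ is $e'$-close to a slope $q'$, where
$$
e'\le CK^{-2}e+C+C\sqrt{\mathcal E\log s},\qquad|q'-q|\le Ce/s.\tag{14}
$$
Fix an integer $K$ with $2CK^{-2}\le K^{-3/2}$. We iterate (14) over scales, as in [AS].

**Lemma 8.** Put $\varepsilon_R=(R^{-\nu}+\mu/R)^{1/2}(\log R)^{1/2}$, and assume it is small. Let $L\to\infty$ with $N/L\to p_1$ and $B/L\to b_p$. Under $\mathsf E\langle\cdot\rangle_0$, the surface is $C\varepsilon_RR$-close to slope $p$ on $Q_R$ with probability $1-O(R^{-20})-o(1)$.

*Proof.* We first show that $h$ is $o(L)$-close to slope $p$ on $Q_{L/4}$, with probability tending to 1. For a piece of the cylinder between two multiples of $L$, put
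$$
\mathcal I=\int\big[\sigma(\nabla\bar h)-\sigma(p)-\nabla\sigma(p)\cdot(\nabla\bar h-p)\big]\ \ge\ c\int|\nabla\bar h-p|^2 .
$$
Given the two end sections up to constants, the fields and the force contribute the weight $\exp(-b_p\int\partial_2h+o(L^2))$. Suppose the end sections are within $\varepsilon L$ of linear. They can then be joined to a plane of slope $p$ within time $C\varepsilon L$. So (8) and (9) give $\mathcal I\le C\varepsilon L^2$ with probability tending to 1.

Apply this first to $|t|\le jL$ with $\varepsilon=1$. For large $j$, it yields a section on each side of the origin that is within $\varepsilon(j)L$ of linear, where $\varepsilon(j)\to0$. A second application, between these two sections, proves the claim.

Now descend through the scales $s=K^iR$. At each one, Lemma 7(a) lets us apply (14) with $\mathcal E=s^{2-\nu}+C\mu s$. The ratio $e/s$ is multiplied by at most $K^{-1/2}$ and then increased by $O(\varepsilon_s)$. Summing the errors and the changes of slope proves the lemma. ∎

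Taking $\mu=0$ shows that in a plane state $h(y)-h(0)-p\cdot y=O(|y|^{1-\nu/3})$ almost surely.

### 4.2 Response to a point force

**4.2.1.** Let $\mathsf Q(k)=k\cdot\nabla^2\sigma(p)k$, and let a dot denote $\partial_\alpha$ at fixed $p$. Theorem 2 implies
$$
(k\cdot\nabla\sigma_\alpha)(k\cdot\nabla\lambda)=\dot\lambda\,\mathsf Q(k)+k_1k_2 .\tag{15}
$$
To see this, put $r_i=U_{i\lambda}/U_{i\theta}$ and $P=U_{1\theta}U_{2\theta}$. From $\dot U_1=\dot U_2=0$ we get $\dot\lambda=1/(r_2-r_1)$ and $\dot V_i=\dot\lambda\,U_{i\theta}(\kappa^2+r_i^2)$. If the tangent vector $k$ has coordinates $(d\theta,d\lambda)$, then
$$
\begin{gathered}
k_1k_2=-P(d\theta+r_1d\lambda)(d\theta+r_2d\lambda),\qquad \dot\lambda\,\mathsf Q(k)=P(d\theta^2+\kappa^2d\lambda^2),\\
k\cdot\nabla\sigma_\alpha=P\big((\kappa^2-r_1r_2)d\lambda-(r_1+r_2)d\theta\big).
\end{gathered}
$$
These three formulas give (15).

**4.2.2.** For real $\varphi\in C_c^\infty(\mathbb R^2)$, define $\Theta$ by $\hat\Theta=-k_1k_2|\hat\varphi|^2$. Put
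$$
\|\varphi\|_p^2=\int\frac{k_1^2k_2^2\,|\hat\varphi(k)|^2}{\mathsf Q(k)}\frac{d^2k}{(2\pi)^2},\qquad
\tau=\frac1{2\pi\kappa},\qquad \mathfrak a=\frac{d\tau}{d\lambda}=\frac{(\kappa^2-\pi^2)^2}{4\pi\kappa^3}.
$$

**Lemma 9.** Let $u$ minimize $\mathcal J$ with $\mu=1$ on $Q_{T^{10}}$, and suppose it is $\varepsilon T^{10}$-close to slope $p$. There is a constant $s_0$ such that, as $\varepsilon\to0$ and $T\to\infty$, we have $\nabla u\in\mathcal N$ and $|\nabla^2u|\le C$ for $s_0\le|y|\le T^2$, and
$$
\int_{|y|>s_0}\Theta(y/T)\,\sigma_\alpha(\nabla u)\,dy=-\big(\tfrac12\mathfrak a\|\varphi\|_p^2+o(1)\big)\log T .
$$

*Proof.* *Step 1: a crude bound.* If $u$ is $e$-close to some slope on $Q_s$, it satisfies the hypothesis of (14) with $\mathcal E=2e$. Hence $e'\le K^{-3/2}e+C\log s$. Iterating, we get $e\le C\log s$ for $s_0\le s\le T^3$.

Let $q$ be the slope obtained at scale $T^3$, so that $q\to p$, and put $v=u-q\cdot y$. By (13),
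$$
|\nabla v|+|y|\,|\nabla^2v|\le C\,\frac{\log|y|}{|y|},\qquad s_0\le|y|\le T^3/10 .
$$

*Step 2: the leading term.* From now on, derivatives of $\sigma$ are taken at $q$. Let $A=\nabla^2\sigma$, and let $G$ be the fundamental solution, $-\operatorname{div}A\nabla G=\delta_0$. Put $E=\nabla\sigma(\nabla u)-\nabla\sigma(q)-A\nabla v$ for $|y|>s_0$, and $E=0$ otherwise.

A test function $\zeta$ that is constant on $|y|\le2s_0$ gives an admissible variation of $u$. Modifying a general $\zeta$ supported in $|y|<T^3/10$ to be of this form, we get
$$
\int(A\nabla v+E)\cdot\nabla\zeta=\zeta(0)+O\Big(\sup_{|y|\le4s_0}|\nabla\zeta|\Big).\tag{16}
$$
The error term is represented by a vector measure $E_0$ of bounded mass supported in $|y|\le4s_0$. So, with $E$ truncated to $|y|<T^3/10$, the function $v$ is the sum of $G$, of $G*\operatorname{div}(E-E_0)$, and of an $A$-harmonic function.

Step 1 gives $|E|+|y||\nabla E|\le C|y|^{-2}\log^2|y|$. So the second summand has gradient $O(|y|^{-2}\log^3|y|)$ for $8s_0\le|y|\le T^3/20$. The third has gradient $O(T^{-3}\log T)$ there, by the maximum principle. Hence
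$$
\nabla v=\nabla G+O(|y|^{-2}\log^3|y|),\qquad s_0\le|y|\le2T^{3/2}.
$$
In particular, $E_i=\frac12\nabla G\cdot(\partial_iA)\nabla G+O(|y|^{-5/2})$ in this range.

*Step 3: the resonance.* For any derivative $\partial$ in $p$ or $\alpha$,
$$
\int_{1<|y|<T}\nabla G\cdot(\partial A)\nabla G=\frac{\operatorname{tr}(A^{-1}\partial A)}{4\pi\kappa}\log T=-\partial\tau\,\log T.\tag{17}
$$
Since $\int\Theta=0$, Taylor expansion shows that the integral in the lemma equals
$$
\int\Theta(y/T)\,\nabla\sigma_\alpha\cdot\nabla v\,dy-\tfrac12\Theta(0)\,\dot\tau\log T+O(1).
$$

Let $\zeta=-G*(\nabla\sigma_\alpha\cdot\nabla\Theta)$. It is odd, and $|\zeta|+|y||\nabla\zeta|=O(|y|^{-3})$. Use $T\zeta(y/T)$, cut off at $|y|\approx T^{3/2}$, as the test function in (16). By Step 2 and (17),
$$
\int\Theta(y/T)\,\nabla\sigma_\alpha\cdot\nabla v=-\int E\cdot\nabla\zeta(y/T)+O(1)=\tfrac12\nabla\zeta(0)\cdot\nabla\tau\,\log T+O(1).
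$$
The total coefficient of $\log T$ is therefore
$$
\frac{\mathfrak a}2\int\Big[\frac{(k\cdot\nabla\sigma_\alpha)(k\cdot\nabla\lambda)}{\mathsf Q(k)}-\dot\lambda\Big]\hat\Theta(k)\,\frac{d^2k}{(2\pi)^2}.
$$
By (15), and since $q\to p$, it tends to $-\frac12\mathfrak a\|\varphi\|_p^2$. ∎

### 4.3 The variance

**4.3.1.** Let $\eta=\nu/100=1/2500$. For large $r$, apply Theorem 1 with
$$
\phi(y)=\varphi(y/r),\qquad T=r^\eta,\qquad\mu=r/T,
$$
and write $X_r,W_r$ for $X,W$. Then $\Theta_\phi(z)=\Theta(z/r)+O(1/r)$. Put $R=\mu T^{10}$, rounded to an integer, and let $L\to\infty$ before $r\to\infty$.

Outside an event of probability $O(r^{-20})+o(1)$, Lemmas 8 and 7(a) both apply on $Q_R$. Let $u$ be the minimizer in Lemma 7(a). It is $o(R)$-close to slope $p$. Indeed, on $\partial Q_R$ it lies between two planes of slope $p$ at distance $o(R)$. By truncation it stays above the lower one. Its excess $z$ over the upper one satisfies $c\|\nabla z\|_2^2\le\mu z(0)\le C\mu R$, so (11) bounds $z$.

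Thus Lemma 9 applies to $\mu^{-1}u(\mu\,\cdot)$. By (12) and (11),
$$
\operatorname{osc}(h-u)\le R^{1-\nu/3}\quad\text{on }\{s_0\mu\le|y|\le Cr\}.
$$

Tile this annulus by squares of side $s_1\approx r^{1-\nu/8}$. Since $|\nabla^2u|\le C/\mu$ and
$$
R^{1-\nu/3}/s_1+s_1/\mu=o(r^{-\nu/10}),
$$
the surface is $o(r^{-\nu/10}s_1)$-close on each square to the slope of $u$ at its center.

For each square, condition on the boundary values of $h$. On the event that they are $r^{-\nu/10}s_1$-close to a slope in $\mathcal N$, use Lemma 7(b). The total error is $O(r^{2-\nu/20})=o(\mu^2)$. The region $|y|\le2s_0\mu$ contributes $O(\mu^2)$. The exceptional events are negligible by Cauchy–Schwarz. Hence
$$
\sum_z\Theta_\phi(z)\,\mathsf E\big[w(z)\langle\mathsf s(z)\rangle_0\big]=-\int_{|y|>s_0\mu}\Theta(y/r)\,\sigma_\alpha(\nabla u)\,dy+O(\mu^2),
$$
where the integral is averaged over the boundary values on $Q_R$. Lemma 9 and Theorem 1 now give the exact asymptotics
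$$
\mathsf E\,W_r^2=\big(\mathfrak a\|\varphi\|_p^2+o(1)\big)\,\mu^2\log(r/\mu).\tag{18}
$$

This is uniform in $B$ as long as $B/L\to b_p$. Divide the interval of fields in Definition 1 into intervals of length $\mu$, and use the inequality in Theorem 1 on each. Since $(\langle X_r\rangle^\beta)^2\le\langle X_r^2\rangle^\beta$ and $X_r$ is a bounded local function, we obtain the first part of the following theorem.

**Theorem 3.** Let $\alpha>0$, let $p$ be an interior slope, and let $\kappa^2=\det\nabla^2\sigma(p)>\pi^2$. In every plane state of slope $p$, the centered statistics $X_r=\sum_y\varphi(y/r)D_1D_2h(y)$ satisfy
$$
\liminf_{r\to\infty}\frac{\mathsf EX_r^2}{\log r}\ \ge\ \eta\,\frac{(\kappa^2-\pi^2)^2}{4\pi\kappa^3}\,\|\varphi\|_p^2
$$
for every real $\varphi\in C_c^\infty(\mathbb R^2)$. Moreover,
$$
\liminf_{n\to\infty}\frac{\mathcal W_n^2}{(\log n)^2}\ \ge\ \frac\eta{16\pi^2}\Big(1-\frac{\pi^2}{\kappa^2}\Big)^2 .
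$$

*Proof of the second part.* Let $\mathsf S$ be the spectral measure of $h$ on $[-\pi,\pi]^2\setminus\{0\}$. Let $\mathsf D_n$ be the Fourier transform of the uniform distribution on the box. Then $\mathcal W_n^2\ge\int(1-|\mathsf D_n|^2)\,d\mathsf S$. Also $\mathsf EX_r^2=\int|c_r|^2d\mathsf S$, where Poisson summation gives
$$
|c_r(k)|\le r^2|k_1k_2\hat\varphi(rk)|+C|k|^2r^{-5}.
$$

Fix $\varepsilon>0$. Choose $\varphi$ so that $\int_0^\infty r^4|k_1k_2\hat\varphi(rk)|^2\,dr/r$ is at most 1 for every direction of $k$, and is close to 1 outside small angles around the axes. Since $(2\pi)^{-2}\int_{|k|=1}\mathsf Q^{-1}=1/(2\pi\kappa)$, we can arrange that $\|\varphi\|_p^2\ge(1-\varepsilon)/(2\pi\kappa)$.

For a large constant $r_0$,
$$
\int_{r_0}^{n/r_0}|c_r(k)|^2\frac{dr}r\le\min\big(1+\varepsilon,\ C(n|k|/r_0)^4\big)\le(1+2\varepsilon)\big(1-|\mathsf D_n(k)|^2\big).
$$
Integrate this against $\mathsf S$ and use the first part. This gives
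$$
(1+2\varepsilon)\,\mathcal W_n^2\ge\Big(\frac{\eta\,\mathfrak a(1-\varepsilon)}{4\pi\kappa}-o(1)\Big)(\log n)^2 .
$$
Let $\varepsilon\to0$. ∎

### 4.4 Universality

**4.4.1.** On the cylinder, Theorem 1 bounds the variance of the thermal average $\langle X\rangle^\beta$ at a fixed field. So the extra logarithm comes from the disorder. It is not produced by thermal noise or by the mixing of fields in Definition 1.

**4.4.2.** In the physics normalization, the increments of $2\pi h$ over a distance $n$ have variance $\mathcal A(\log n)^2$, and the reduced temperature is $\vartheta=1-\pi/\kappa$. The constant of Theorem 3 with $\eta$ replaced by 1 corresponds to
$$
\mathcal A=\tfrac12(1-\pi^2/\kappa^2)^2=2\vartheta^2(1-\vartheta/2)^2 .
$$
This agrees with the two-loop result $2\vartheta^2-2\vartheta^3+O(\vartheta^4)$ of [P], where the same closed form appears as a guess. Formula (18) establishes this amplitude exactly for the free energy of a large point force. The factor $\eta$ appears in Theorem 3 because our estimates need a force as large as $r^{1-\eta}$.

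We expect Theorem 3 to hold with equality and $\eta=1$, for any reasonable law of the weights. We have not proved this, nor that the plane state of a given slope is unique.

## Appendix. Proof of Lemma 5

**(a)** Put $\mathsf f=1/(y(s)+i\theta)$. Since $y'=1-\pi^2\lambda/\sinh^2\pi s$ and $y\to\infty$ at both ends, we have $\int\mathsf f^2y'\,ds=0$. Also
$$
U_\theta=\frac1\pi\operatorname{Re}\int\mathsf f^2ds,\qquad V_\lambda=\pi\operatorname{Re}\int\mathsf f^2\coth^2\pi s\,ds .
$$
These give $V_\lambda=\kappa^2U_\theta$. The identity $V_\theta=-U_\lambda$ is immediate.

In the same way, $\Phi(k,\lambda)=k\int_0^\infty e^{-ky(s)}ds$ is the bounded solution of $\Phi_{\lambda\lambda}=k^2\kappa^2\Phi$ with $\Phi(k,0)=1$, and $U=\frac12+\frac1\pi\int_0^\infty\Phi\sin k\theta\,\frac{dk}k$. So $U$ is the probability that the diffusion with generator $\partial_\lambda^2+\kappa^2\partial_\theta^2$ leaves the half-plane at a positive $\theta$. Its displacement in $\theta$ is a mixture of centered Gaussians, so $U_\theta>0$.

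**(b)** We use Radó's argument. If $J$ vanished somewhere, a nonzero linear combination $F$ of $U_1$ and $U_2$ would have a critical point, with value $c$ say. At least four sectors in which $F-c$ has alternating signs meet there. By the maximum principle they lie in distinct components of $\{F\ne c\}$.

By optional stopping, each component borders one of the three boundary intervals on which $F$ is constant, and that constant is not $c$. Each such interval borders only one component. This is a contradiction.

Along a level curve of $U_2$, the function $U_1$ is therefore strictly monotone in $\lambda$. It goes from 1 at $\lambda=0$ to $U_2$ at $\lambda=\infty$. This proves (b).

**(c)** By (a), $dV_1\wedge dU_2=dV_2\wedge dU_1$. So the form $V_1dU_2-V_2dU_1$ has a primitive $\sigma^*$. Its Hessian is $dV_1\,dU_2-dV_2\,dU_1=J(d\theta^2+\kappa^2d\lambda^2)$. Boundedness and smoothness in $\alpha$ are shown in the proof of (d).

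**(d)** Let $\lambda\ge1$ and $\mathsf r=|\theta+i\pi\lambda|$. Comparing $y(s)$ with $s+\pi\lambda$ gives
$$
U_\theta=(\lambda+O(1))/\mathsf r^2,\qquad V=\log\mathsf r+O(1/\lambda).
$$
So $\pi\rho$, $\pi(1-p_1)$ and $-\pi p_2$ are, up to factors $1+O(1/\lambda)$, the angles of the triangle with vertices $\theta+i\pi\lambda$, $-\alpha$, $0$. By (7) and the law of sines,
$$
\nabla(\sigma^*-\sigma_0+\rho\log\alpha)=O(1/\lambda).
$$
Normalize $\sigma^*$ to vanish on the side $\rho=0$, and integrate from that side at fixed $p_2$. This proves the first claim.

Now let $\lambda\le1$. Split the integral for $U_\theta$ at $s=\sqrt\lambda$, and write $1=y'+\pi^2\lambda/\sinh^2\pi s$ beyond that point. This gives $U_\theta=O(\sqrt\lambda\,\theta^{-2})$ and $U_{\theta\theta}=O(\sqrt\lambda\,|\theta|^{-3})$. Directly from the definition,
$$
|V|\le C\log(2+|\theta|)+\frac C{|\theta|+\sqrt\lambda},\qquad V_\theta=O(1/|\theta|)\ \text{ for }|\theta|\ge1 .
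$$

As $\lambda\to0$, $V\to\psi(|\theta|)$ locally uniformly on $\theta\neq0$. Indeed, Binet's formula gives $\psi(|\theta|)+1/(2|\theta|)$ for the integral with $\lambda=0$, and the range $s\asymp\lambda$ contributes $-1/(2|\theta|)$.

These bounds show that $\sigma^*\to0$ as $\theta\to\pm\infty$, for every $\lambda$. So
$$
\sigma^*=\int_{-\infty}^\theta(V_1U_{2\theta}-V_2U_{1\theta})\,d\theta' ,
$$
which is smooth in $\alpha$. This integral is bounded, it is $O(\sqrt\lambda\,\theta^{-2}\log|\theta|)$ at infinity, and it tends to $-\psi(\alpha)\mathbf 1_{(-\alpha,0)}(\theta)$ as $\lambda\to0$. This proves the remaining claims.

**(e)** The area in $\Delta$ of the region $\{\lambda>\lambda_0\}$ is
$$
\int\rho\,U_\theta\,d\theta=\frac1\pi\int_0^\infty\Phi(k,\lambda_0)^2\sin k\alpha\,\frac{dk}k .
$$
Hence, as distributions in $\alpha>0$,
$$
\int_\Delta\log\lambda\,dp=\frac1\pi\int_0^\infty\mathcal R(k)\sin k\alpha\,\frac{dk}k,\qquad
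\mathcal R(k)=\lim_{\varepsilon\to0}\Big(\log\varepsilon+\int_\varepsilon^\infty\Phi^2\frac{d\lambda}\lambda\Big).
$$
The limit is monotone and is dominated by $C(1+|\log k|)$.

The bounded solution of $\Phi''=(c_1^2+c_2/\lambda)\Phi$ with $\Phi(0)=1$ is the Whittaker function $\Gamma(1+t)W_{-t,1/2}(2c_1\lambda)$, where $t=c_2/(2c_1)$. With $\gamma_E$ denoting Euler's constant, it satisfies
$$
\Phi'(\varepsilon)=c_2\big(\log2c_1\varepsilon+\psi(1+t)+2\gamma_E\big)-c_1+o(1).
$$
The Wronskian of $\Phi$ and $\partial_{c_2}\Phi$ gives $\int_\varepsilon^\infty\Phi^2d\lambda/\lambda=-\partial_{c_2}\Phi'(\varepsilon)+o(1)$. In our case $c_1=\pi k$, $c_2=k^2$ and $t=k/2\pi$. With $\Upsilon(t)=\psi(1+t)-\log t$, we get
$$
\mathcal R=-2\log k-2\gamma_E-1-(t\Upsilon)' .
$$

The first three terms contribute $\log\alpha-\frac12$. For the last one we use the Ramanujan–Guinand formula $2\int_0^\infty\Upsilon(t)\cos2\pi\alpha t\,dt=\Upsilon(\alpha)$ [Gu]. It shows that this term contributes
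$$
\int_0^\alpha t\,\Upsilon'(t)\,dt=1-\log\alpha-H(\alpha).
$$
So $\int_\Delta\log\lambda\,dp=\frac12-H(\alpha)$. Since $|\Delta|=\frac12$, this is (e). ∎

## References

[A] A. Aggarwal, Universality for lozenge tiling local statistics, Ann. of Math. 198 (2023).

[AS] S. Armstrong, C. Smart, Quantitative stochastic homogenization of convex integral functionals, Ann. Sci. ENS 49 (2016).

[BPZ] A. Bufetov, L. Petrov, P. Zografos, Domino tilings of the Aztec diamond in random environment and Schur generating functions, preprint (2025).

[CKP] H. Cohn, R. Kenyon, J. Propp, A variational principle for domino tilings, J. Amer. Math. Soc. 14 (2001).

[CO] J. Cardy, S. Ostlund, Phys. Rev. B 25 (1982), 6899.

[CSS] I. Corwin, T. Seppäläinen, H. Shen, The strict-weak lattice polymer, J. Stat. Phys. 160 (2015).

[D] S. Donaldson, A generalised Joyce construction for a family of nonlinear partial differential equations, arXiv:0805.0127.

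[DV] M. Duits, R. Van Peski, The Gamma-disordered Aztec diamond, arXiv:2512.03033.

[GI] T. George, G. Inchiostro, Dimers and Beauville integrable systems, arXiv:2207.09528.

[GK] A. Goncharov, R. Kenyon, Dimers and cluster integrable systems, arXiv:1107.5588.

[GMT] A. Giuliani, V. Mastropietro, F. Toninelli, Height fluctuations in interacting dimers, Ann. Inst. H. Poincaré Probab. Stat. 53 (2017).

[Gu] A. Guinand, Some formulae for the Riemann zeta-function, J. London Math. Soc. 22 (1947).

[KO] R. Kenyon, A. Okounkov, Planar dimers and Harnack curves, Duke Math. J. 131 (2006).

[KOS] R. Kenyon, A. Okounkov, S. Sheffield, Dimers and amoebae, Ann. of Math. 163 (2006).

[LL] B. Laslier, E. Lubetzky, GFF for 3D Ising interfaces in three moves of Tetris, arXiv:2611.16943.

[MS] V. Matveev, M. Salle, Darboux Transformations and Solitons, Springer, 1991.

[MT] Q. Moulard, F. Toninelli, Dimers with layered disorder, preprint (2025).

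[OO] N. O'Connell, J. Ortmann, Tracy–Widom asymptotics for a random polymer model with gamma-distributed weights, arXiv:1408.5326.

[OR] A. Okounkov, N. Reshetikhin, Correlation function of Schur process with application to local geometry of a random 3-dimensional Young diagram, J. Amer. Math. Soc. 16 (2003).

[P] A. Perret, Z. Ristivojevic, P. Le Doussal, G. Schehr, K. Wiese, Super-rough glassy phase of the random field XY model in two dimensions, arXiv:1204.5685.

[Sa] O. Savin, Small perturbation solutions for elliptic equations, Comm. Partial Differential Equations 32 (2007), 557–578.

[Se] T. Seppäläinen, Scaling for a one-dimensional directed polymer with boundary conditions, Ann. Probab. 40 (2012).

[Sh] S. Sheffield, Random surfaces, Astérisque 304 (2005).

[TD] J. Toner, D. DiVincenzo, Phys. Rev. B 41 (1990), 632.

[ZLH] C. Zeng, P. Leath, T. Hwa, Phys. Rev. Lett. 83 (1999), 4860.
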